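\documentclass[12pt]{amsart}
\usepackage{amssymb,amscd}

\newcommand{\mm}{\mathfrak m}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\PH}{\overline{\mathbb{P}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sch}{\mathbb{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bR}{\overline{\mathcal{R}}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bM}{\overline{M}}
\newcommand{\bS}{\overline{S}}
\newcommand{\bV}{\overline{V}}
\newcommand{\bC}{\overline{C}}
\newcommand{\bw}[1]{{\textstyle\bigwedge^{#1}}}

\DeclareMathOperator{\chara}{char}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\slope}{slope}
\DeclareMathOperator{\ind}{index}

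\newtheorem{thm}{\bf Theorem}[section]
\newtheorem{lem}[thm]{\bf Lemma}
\newtheorem{cor}[thm]{\bf Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{\bf Remark}
\numberwithin{equation}{section}

\title[The Green-Lazarsfeld index of Veronese subrings]{The Green-Lazarsfeld index of Veronese subrings in characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in characteristic $0$, the $c$-th Veronese subring of a
polynomial ring has property $N_{3c-3}$ for every $c\geq 3$. This is optimal
as soon as there are three variables, and it settles a conjecture of Ottaviani
and Paoletti. The same lower bound follows for every standard graded algebra
when $c$ is large.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

One way to measure the simplicity of a projective embedding is to count for how
many steps the resolution of its ideal stays linear. Let $R$ be a standard
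graded algebra over a field $K$, written as a quotient of a polynomial ring $T$.
Following Green and Lazarsfeld \cite{GL}, one says that $R$ has
\emph{property $N_p$} if the graded Betti numbers $\beta^T_{i,l}(R)$ vanish
whenever $i\leq p$ and $l\geq i+2$. The supremum of these $p$ is the
\emph{Green-Lazarsfeld index} $\ind(R)$.

In this paper we determine the index of the Veronese subrings
$S^{(c)}=\bigoplus_i S_{ic}$ of $S=K[X_1,\dots,X_n]$ when $\chara K=0$. The
cases $n\leq 2$ and $c\leq 2$ are classical; see J\'ozefiak, Pragacz and Weyman
\cite{JPW} for $c=2$. For $n\geq 3$ and $c\geq 3$ the known bounds are
\begin{equation}
\label{eq:known}
c+1\leq \ind(S^{(c)})\leq 3c-3.
\end{equation}
Green \cite{Gr} proved property $N_c$, and Bruns, Conca and R\"omer \cite{BCR}
raised this to $N_{c+1}$. Rubei \cite{Ru} had obtained $N_4$ for $c=3$. The
upper bound is a theorem of Ottaviani and Paoletti \cite{OP}, who conjectured
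that it is always attained. This was known for $n=3$ (see \cite{Bi,OP}), and Vu
\cite{Vu} proved it for $c=3$ and all $n$ with the help of a computer. For
$c\geq 4$ and arbitrary $n$ we know of no improvement of (\ref{eq:known}). The
conjecture is the first open case of the description of the quadratic strand
proposed by Ein and Lazarsfeld \cite{EL}. Park \cite{Pa} and Kemeny \cite{Ke}
have made progress on other parts of the Betti table.

Let $\mm=(X_1,\dots,X_n)$, and let $H_i(\mm^c)$ be the Koszul homology of
$\mm^c$. For $\chara K=0$ and $c\geq 3$ we prove the following.
\begin{itemize}
\item[(i)] $\ind(S^{(c)})=3c-3$ for every $n\geq 3$; see Theorem \ref{thm:index}.
\item[(ii)] More generally, $H_i(\mm^c)_{ic+d}=0$ if $d\geq 2c$ and
$i\leq 2d-c-3$; see Theorem \ref{thm:koszul}.
\item[(iii)] If $R$ is a standard graded quotient of $S$, then
$\ind(R^{(c)})\geq 3c-3$ for $c\gg 0$, and for all $c\geq 3$ if $R$ is Koszul;
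see Corollary \ref{cor:standard}.
\end{itemize}

We work with the kernel bundle $M_c$ of $\cO(c)$ on $\PP^{n-1}$. Section
\ref{sec:kernel} recalls its relation to Koszul homology and gives a resolution
to which Bott's theorem applies. In Section \ref{sec:lines} we restrict this
resolution to all lines and all planes. The tool is the Penrose transform, for
which we refer to Baston and Eastwood \cite{BE}, combined with Kostant's theorem
\cite{Ko}. The outcome is Theorem \ref{thm:firstrow}: in a suitable range, each
irreducible representation of $\GL_n$ in the first cohomology of
$\bigwedge^aM_{c-1}\otimes\bigwedge^jM_c(t)$ has a long first row. This already
gives property $N_{2c}$, and hence Vu's theorem.

Section \ref{sec:hyperplane} contains an induction on $c$, based on the
inclusion $M_{c-1}\subset M_c$ given by a linear form $h$. Kemeny \cite{Ke} uses
the same inclusion for the linear strand, and the pattern of the induction is
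that of Green's hyperplane restriction theorem \cite{Gr2}. The obstructions live
on the hyperplane $h=0$. They need not vanish, but by Theorem \ref{thm:firstrow}
their first rows are too long for them to map nontrivially to a representation
of $\GL_n$. Statements (i)--(iii) are deduced in Section \ref{sec:index}, where
we also discuss positive characteristic.

\section{Kernel bundles}
\label{sec:kernel}

Unless we say otherwise, $K$ has characteristic $0$. Betti numbers do not change
under field extensions, so we take $K$ algebraically closed. Let $n\geq 2$,
$V=S_1$ and $\PP=\Proj S$. The Koszul complex of $\mm^c$ is
$\bigwedge^\bullet S_c\otimes S$, and we write $\partial$ for its differential.
With $T=\Sym(S_c)$ one has, by \cite[Lemma 4.1]{BCR},
\begin{equation}
\label{eq:betti}
\beta^T_{i,l}(S^{(c)})=\dim_K H_i(\mm^c)_{lc}.
\end{equation}
Let $M_c$ be the kernel of the evaluation map $S_c\otimes\cO\to\cO(c)$ on $\PP$.
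For $m\geq 1$ there is an exact sequence
\begin{equation}
\label{eq:shift}
0\to \bw{m}M_c\to \bw{m}S_c\otimes\cO\xrightarrow{\ \partial\ }\bw{m-1}M_c(c)\to 0.
\end{equation}

\begin{lem}
\label{lem:green}
Let $t\geq 0$.
\begin{enumerate}
\item[(a)] $H^1(\bigwedge^mM_c(t))\cong H_{m-1}(\mm^c)_{mc+t}$ for $m\geq 1$.
\item[(b)] $H^1(\bigwedge^mM_c(t))=0$ if $m\leq t+1$.
\end{enumerate}
\end{lem}

\begin{proof}
The sections of $\bigwedge^{m-1}M_c(t+c)$ are the Koszul cycles of homological
degree $m-1$ and total degree $mc+t$. So (a) follows from (\ref{eq:shift}) and
$H^1(\cO(t))=0$. Part (b) is Green's theorem, which says that
$H_i(\mm^c)_{ic+d}=0$ for $d\geq i+c$; see \cite[Theorem 2.2]{Gr} or
\cite[Corollary 3.7]{BCR}.
\end{proof}

We write $\Sch_\lambda$ for the Schur functor of highest weight $\lambda$, and
$|\lambda|=\sum\lambda_i$. We say that $\lambda$ \emph{occurs} in a
$\GL(V)$-module if $\Sch_\lambda V$ is a composition factor of it.

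Let us recall Bott's theorem \cite[Section 4.1]{We}. Consider a variety of flags
of quotients of $V$. An irreducible homogeneous bundle on it is a tensor product
of Schur functors of the tautological subquotients, which we list starting from
the smallest quotient of $V$. Concatenating their highest weights gives
$\gamma\in\Z^n$, and we call
$$
(\gamma_1,\ \gamma_2-1,\ \dots,\ \gamma_n-n+1)
$$
the \emph{shifted weight}. If two of its entries are equal, the bundle has no
cohomology. Otherwise there is exactly one non-zero cohomology group. Its degree
is the number of pairs of entries that stand in increasing order. It is
isomorphic to $\Sch_\lambda V$, where the shifted weight of $\lambda$ is the
decreasing rearrangement of that of $\gamma$. In particular,
\begin{equation}
\label{eq:bott1}
\lambda_1\geq\gamma_1.
\end{equation}
The same rule computes direct images along flag bundles.

Set $\cR=M_1$. The shifted weight of $\Sch_\mu\cR(t)$ is
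$(t,\mu_1-1,\mu_2-2,\dots)$. For $q\geq 1$ we obtain
\begin{equation}
\label{eq:bott2}
H^q(\Sch_\mu\cR(t))\neq 0\quad\Longrightarrow\quad \mu_q\geq t+q+1.
\end{equation}

The bundles that we need are
$$
M_c^{a,j}=\bw{a}M_{c-1}\otimes\bw{j}M_c .
$$
To resolve them, let $C^c$ be the complex with terms
$C^c_i=\bigwedge^{i+1}\cR\otimes S_{c-1-i}$, $i\geq 0$. It is the degree $c$ part
of the Koszul complex $\bigwedge^\bullet\cR\otimes S$ with the term
$S_c\otimes\cO$ removed. Put
\begin{equation}
\label{eq:F}
F_\bullet=\bw{a}C^{c-1}\otimes\bw{j}C^c(t).
\end{equation}
Here the exterior power of a complex is the sign-isotypic summand of its tensor
power. For a linear subspace $\Pi\subset\PP$ we denote by $\bR$ and $\bC^c$ the
analogues of $\cR$ and $C^c$ on $\Pi$, and by $\mathfrak a\subset S$ the ideal of
$\Pi$.

\begin{lem}
\label{lem:resolution}
\begin{enumerate}
\item[(a)] The complex $F_\bullet$ is a finite $\GL(V)$-equivariant resolution of
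$M_c^{a,j}(t)$. Each $F_i$ is a direct sum of bundles
$\Sch_\mu\cR(t)\otimes W_\mu$, where $\mu$ is a partition of $a+j+i$ and $W_\mu$
is a representation of $\GL(V)$.
\item[(b)] Write $V=Q\oplus N$ with $N=\mathfrak a_1$. Then $F_\bullet|_\Pi$ is
homotopy equivalent, equivariantly for $\GL(Q)\times\GL(N)$, to
$$
\bigoplus_{a_0\leq a,\ j_0\leq j}
\bw{a-a_0}\mathfrak a_{c-1}\otimes\bw{j-j_0}\mathfrak a_c\otimes
\bw{a_0}\bC^{c-1}\otimes\bw{j_0}\bC^c(t).
$$
\end{enumerate}
\end{lem}

\begin{proof}
(a) At a point of $\PP$, a basis of the fiber of $\cR$ is a regular sequence
generating the ideal of the point. The fiber of $M_c$ is the degree $c$ part of
this ideal. Hence $C^c$ resolves $M_c$. Tensor products of resolutions of vector
bundles by vector bundles are again resolutions, and so are their isotypic
summands. Finally, $F_i$ is a direct summand of a sum of bundles
$\cR^{\otimes(a+j+i)}(t)\otimes W$.

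(b) We have $\cR|_\Pi=\bR\oplus(N\otimes\cO_\Pi)$. Hence the restriction of
$\bigwedge^\bullet\cR\otimes S$ is the tensor product of
$\bigwedge^\bullet\bR\otimes\Sym Q$ and $\bigwedge^\bullet N\otimes\Sym N$. The
second factor is the direct sum of $K$ and a contractible complex. It follows
that $C^c|_\Pi$ is the direct sum of $\bC^c$, of $\mathfrak a_c\otimes\cO_\Pi$
placed in degree $0$, and of a contractible complex. Now take exterior powers.
\end{proof}

\section{Restriction to lines and planes}
\label{sec:lines}

In this section $n\geq 3$ and $k\in\{1,2\}$. Let $G$ be the Grassmannian of
$k$-planes in $\PP$, with tautological sequence
$$
0\to\cN\to V\otimes\cO_G\to\cQ\to 0,
$$
where $\cQ$ has rank $k+1$. Let $Y\subset\PP\times G$ be the incidence variety,
with projections $\rho\colon Y\to\PP$ and $\pi\colon Y\to G$. On $Y$ the bundle
$\cN$ is a subbundle of $\rho^*\cR$, and the quotient $\bR$ has rank $k$. The map
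$\rho$ is the Grassmann bundle of rank $k$ quotients of $\cR$. Thus
$$
\Omega^s=\Omega^s_{Y/\PP}=\bw{s}(\cN\otimes\bR^*).
$$

For a vector bundle $F$ on $\PP$, let $\DR(F)=\rho^*F\otimes\Omega^\bullet$ be
the relative de Rham complex. We write $R^e\pi_*\DR(F)$ for the complex obtained
by applying $R^e\pi_*$ to each term. Its differentials are only $K$-linear. Using
the top direct image we define
$$
\Phi^r_k(F)=\HH^r\bigl(G,\,R^k\pi_*\DR(F)\bigr).
$$
This is a functor of $F$. For a complex $F_\bullet$ we define
$\HH\Phi^r_k(F_\bullet)$ as the hypercohomology of the total complex of
$R^k\pi_*\DR(F_\bullet)$, with $F_i$ in cohomological degree $-i$. By
functoriality, $\GL(V)$ acts on these spaces when the input is equivariant, and
all the spectral sequences below respect the action.

\begin{lem}
\label{lem:penrose}
Let $F$ be a direct sum of bundles of the form $\Sch_\mu\cR(t)$.
\begin{enumerate}
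\item[(a)] If $\Phi^r_k(F)\neq 0$, then $H^q(F)\neq 0$ for some $q\geq k$ with
$$
q-k\leq r\leq(2k+1)(q-k).
$$
\item[(b)] There are isomorphisms, natural in $F$,
$$
\Phi^0_2(F)\cong H^2(F)\qquad\text{and}\qquad
\Phi^r_1(F)\cong\bigoplus_{\substack{q+2s=r+1\\ 0\leq s<q}}H^q(F).
$$
\end{enumerate}
\end{lem}

\begin{proof}
We first construct the maps in (b). Let $A^s$ be the de Rham cohomology of a
fiber of $\rho$ in degree $2s$. These spaces are generated by the Chern classes
of $\bR$. So the Leray-Hirsch theorem and the projection formula give a natural
isomorphism
\begin{equation}
\label{eq:LH}
\HH^l(Y,\DR(F))\cong\bigoplus_{q+2s=l}H^q(F)\otimes A^s.
\end{equation}
We have $A^0=K$, and for $k=1$ we have $A^s=K$ for $0\leq s\leq n-2$. Truncating
$R\pi_*$ of each term of $\DR(F)$ yields a natural spectral sequence
\begin{equation}
\label{eq:leray}
\HH^r(G,R^e\pi_*\DR(F))\ \Longrightarrow\ \HH^{r+e}(Y,\DR(F)).
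\end{equation}
Since $R^e\pi_*$ vanishes on coherent sheaves for $e>k$, there is an edge map
$\HH^{r+k}(Y,\DR(F))\to\Phi^r_k(F)$. The maps in (b) are its restrictions to the
appropriate summands of (\ref{eq:LH}). They are natural, so from now on we may
assume that $F=\Sch_\mu\cR(t)$.

Let $\Fil^l\subset\rho^*F$ be the subbundle spanned by the tensors with at least
$l$ factors in $\cN$. By the Leibniz rule, the bundles
$\Fil^{l-s}\otimes\Omega^s$ form a subcomplex of $\DR(F)$ for each $l$. The
associated graded complex is $\cO_Y$-linear. Up to the twist by $\cO(t)$, it is
the cochain complex of the abelian Lie algebra $\Hom(\cN,\bR)$ with coefficients
in $\Sch_\mu(\bR\oplus\cN)$. Its terms are completely reducible homogeneous
bundles, so it is homotopy equivalent to its cohomology.

This cohomology is given by Kostant's theorem \cite[Theorem 5.14]{Ko}. Put
$l_i=\mu_i-i$. There is one irreducible summand $\cB_I$ for each subset
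$I=\{i_1<\dots<i_k\}$ of $\{1,\dots,n-1\}$. It lies in degree
$s(I)=\sum_u(i_u-u)$. Its shifted weight consists of $t,l_{i_1},\dots,l_{i_k}$,
followed by the other $l_i$ in decreasing order.

The filtration of $\rho^*F$ splits on every fiber of $\pi$. Since all bundles are
homogeneous, it follows that $R^e\pi_*$ commutes with passing to the associated
graded. For each $e$ we therefore get a spectral sequence
\begin{equation}
\label{eq:kostant}
\bigoplus_I H^{r-s(I)}(G,R^e\pi_*\cB_I)\ \Longrightarrow\ \HH^r(G,R^e\pi_*\DR(F)).
\end{equation}
If $t=l_i$ for some $i$, then by Bott's theorem $F$ has no cohomology and the
left side of (\ref{eq:kostant}) is zero. The lemma holds in this case.

Otherwise let $q$ be the number of $i$ with $l_i>t$, so that $H^q(F)$ is the only
non-zero cohomology group of $F$. By Bott's theorem, $\cB_I$ has a single
non-zero direct image, in degree $e=|I\cap\{1,\dots,q\}|$. Its only cohomology on
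$Y$ is a copy of $H^q(F)$ in degree $q+s(I)$. Hence $\cB_I$ contributes to
(\ref{eq:kostant}) only for this $e$ and for $r+e=q+2s(I)$. The parity of $r+e$
does not depend on $I$, so both (\ref{eq:kostant}) and (\ref{eq:leray})
degenerate.

We conclude that the edge map is surjective, and that $\Phi_k^r(F)$ has one
composition factor $H^q(F)$ for each $I\subset\{1,\dots,q\}$ with
$r=q-k+2s(I)$. For such $I$ we have $0\leq s(I)\leq k(q-k)$, which proves (a).
For $k=1$ each value $0\leq s(I)<q$ is taken once. For $k=2$ the value $r=0$
arises only for $q=2$, and then once. So in (b) the source and the target are
either both zero or both isomorphic to $H^q(F)$. In the second case the source is
the whole of (\ref{eq:LH}), and the map is surjective. This proves (b).
\end{proof}

Next we apply the transform to the resolution (\ref{eq:F}).

\begin{lem}
\label{lem:weights}
Let $c\geq 3$ and $t\geq 0$, and suppose that $\lambda$ occurs in
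$\HH\Phi^r_k(F_\bullet)$ for some $r$.
\begin{enumerate}
\item[(a)] If $k=1$, then $t+2\leq\min\{a,c-1\}+\min\{j,c\}$ and
$2\lambda_1\geq(t+1)(c+1)$.
\item[(b)] If $k=2$, then $3\lambda_1\geq(t+3)c-3$.
\end{enumerate}
\end{lem}

\begin{proof}
Filter the total complex by the de Rham degree $s$. For fixed $s$, the complex
$R^k\pi_*(\rho^*F_\bullet\otimes\Omega^s)$ is an $\cO_G$-linear complex of
homogeneous bundles. Thus $\lambda$ occurs in the cohomology of an irreducible
subquotient $\Sch_\alpha\cQ\otimes\Sch_\nu\cN$ of one of its homology sheaves,
for some $s$. By (\ref{eq:bott1}) we have $(k+1)\lambda_1\geq|\alpha|$.

We bound $|\alpha|$ by looking at the fiber over a $k$-plane $\Pi$, where
$|\alpha|$ is a weight of the center of $\GL(Q)$. By Lemma
\ref{lem:resolution}(b), it is a weight of a non-zero complex
$$
\bw{a-a_0}\mathfrak a_{c-1}\otimes\bw{j-j_0}\mathfrak a_c\otimes
H^k\Bigl(\Pi,\ \bw{a_0}\bC^{c-1}\otimes\bw{j_0}\bC^c(t)\otimes\bw{s}(N\otimes\bR^*)\Bigr).
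$$
The center acts on $\mathfrak a$ with weights $\geq 0$, on $\bC^c$ with weight
$c$, and on $\bR^*$ with weight $-1$. Therefore
\begin{equation}
\label{eq:weight}
(k+1)\lambda_1\geq a_0(c-1)+j_0c+t-s.
\end{equation}
The terms of $\bC^{c-1}$ and $\bC^c$ involve $\bigwedge^i\bR$ only for $i\leq k$.
So the bundles under $H^k$ are sums of bundles $\Sch_\kappa\bR(t)$ with
$\kappa\in\Z^k$ and $|\kappa|\leq k(a_0+j_0)-s$. One of them has $H^k\neq 0$, and
then $\kappa_k\geq t+k+1$ by (\ref{eq:bott2}). Hence
\begin{equation}
\label{eq:count}
a_0+j_0\geq t+k+1+s/k.
\end{equation}

Let $k=1$. Then $\bC^{c-1}$ and $\bC^c$ are vector bundles of ranks $c-1$ and $c$
placed in degree $0$. So $a_0\leq c-1$ and $j_0\leq c$, and (\ref{eq:count})
gives the first inequality in (a). Moreover
$$
2\lambda_1\geq(a_0+j_0)c-a_0+t-s\geq(t+2+s)c-(c-1)+t-s\geq(t+1)(c+1).
$$
For $k=2$, we use $c\geq 3$ and obtain
\begin{equation*}
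3\lambda_1\geq(t+3+s/2)(c-1)+t-s\geq(t+3)c-3.\qedhere
\end{equation*}
\end{proof}

We can now prove the main result of this section.

\begin{thm}
\label{thm:firstrow}
Let $c\geq 3$, $t\geq 0$ and $a+j\leq 3t+1$. If $\lambda$ occurs in
$H^1(M_c^{a,j}(t))$, then at least one of the following holds:
\begin{itemize}
\item[(I)] $t+2\leq\min\{a,c-1\}+\min\{j,c\}$ and $2\lambda_1\geq(t+1)(c+1)$;
\item[(II)] $2t+2\leq a+j$ and $3\lambda_1\geq(t+3)c-3$.
\end{itemize}
\end{thm}

\begin{proof}
Let $X^q$ be the complex with terms $X^q_i=H^q(F_i)$. By Lemma
\ref{lem:resolution}(a) and (\ref{eq:bott2}), for $q\geq 1$ we have
\begin{equation}
\label{eq:rows}
X^q_i\neq 0\quad\Longrightarrow\quad a+j+i\geq q(t+q+1).
\end{equation}
For $q\geq 3$ one has $q(t+q+1)\geq 3t+q^2+q>(3t+1)+(5q-5)$. Hence
\begin{equation}
\label{eq:high}
X^q_i=0\qquad\text{for } q\geq 3\text{ and } i\leq 5q-5.
\end{equation}
The hypercohomology spectral sequence of $F_\bullet$ shows that $\lambda$ occurs
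in $H_{q-1}(X^q)$ for some $q\geq 1$. By (\ref{eq:high}), it occurs in $H_0(X^1)$
or in $H_1(X^2)$.

For $k=1,2$, filtering by $i$ gives a spectral sequence
$$
E^2_{i,r}=H_i\bigl(\Phi^r_k(F_\bullet)\bigr)\ \Longrightarrow\ \HH\Phi^{r-i}_k(F_\bullet),
$$
in which $d^l$ maps position $(i,r)$ to position $(i-l,r-l+1)$. No differential
leaves the position $(i,0)$ from the second page on. Those that arrive there come
from the positions $(i+r+1,r)$ with $r\geq 1$.

Suppose first that $\lambda$ occurs in $H_0(X^1)$, and take $k=1$. By Lemma
\ref{lem:penrose}(b) we have $E^2_{0,0}=H_0(X^1)$. If $\lambda$ occurs in
$\HH\Phi^0_1(F_\bullet)$, then (I) holds by Lemma \ref{lem:weights}(a). If not,
it occurs in $E^2_{r+1,r}$ for some $r\geq 1$. By Lemma \ref{lem:penrose}(b)
again, it occurs in $H_{q+2s}(X^q)$ for some $q\geq 2$ and $0\leq s<q$. Since
$q+2s\leq 3q-2\leq 5q-5$, (\ref{eq:high}) forces $q=2$. So $\lambda$ occurs in
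$H_2(X^2)$ or in $H_4(X^2)$.

It remains to treat the case in which $\lambda$ occurs in $H_i(X^2)$ with
$i\leq 4$. Then $a+j\geq 2t+2$ by (\ref{eq:rows}). Take $k=2$, so that
$E^2_{i,0}=H_i(X^2)$. Suppose that $\Phi^r_2(F_{i+r+1})\neq 0$ for some
$r\geq 1$. By Lemma \ref{lem:penrose}(a) there is a $q$ with $r\leq 5(q-2)$ and
$X^q_{i+r+1}\neq 0$. Then $q\geq 3$ and $i+r+1\leq 5q-5$, contrary to
(\ref{eq:high}). Thus $E^2_{i,0}=E^\infty_{i,0}$, and $\lambda$ occurs in
$\HH\Phi^{-i}_2(F_\bullet)$. Lemma \ref{lem:weights}(b) now gives (II).
\end{proof}

\begin{cor}
\label{cor:lines}
Let $c\geq 3$ and $t\geq c-1$.
\begin{enumerate}
\item[(a)] $H^1(\bigwedge^mM_c(t))=0$ for $m\leq 2t+1$.
\item[(b)] $H^2(M_c^{a,j}(t))=0$ for $a+j\leq 2t+2c$.
\end{enumerate}
\end{cor}

\begin{proof}
(a) For $a=0$ and $j=m$, neither (I) nor (II) can hold.

(b) Let $u\geq 2c-2$ and $a'+j'\leq 2u+1$. Again (I) and (II) both fail, so
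$H^1(M_c^{a',j'}(u))=0$. We apply this with $u=t+c-1$ and $u=t+c$. For
$a\geq 1$ and $j\geq 1$, respectively, (\ref{eq:shift}) gives exact sequences
\begin{gather*}
0=H^1(M_c^{a-1,0}(t+c-1))\to H^2(M_c^{a,0}(t))\to\bw{a}S_{c-1}\otimes H^2(\cO(t)),\\
0=H^1(M_c^{a,j-1}(t+c))\to H^2(M_c^{a,j}(t))\to\bw{j}S_c\otimes H^2(M_c^{a,0}(t)).
\end{gather*}
Since $H^2(\cO(t))=0$, the assertion follows.
\end{proof}

\begin{rem}
By (\ref{eq:betti}) and Lemma \ref{lem:green}(a), Corollary \ref{cor:lines}(a)
implies that $S^{(c)}$ has property $N_{2c}$. For $c=3$ this is the theorem of Vu
\cite{Vu}, and it is optimal by (\ref{eq:known}).
\end{rem}

\section{Restriction to a hyperplane}
\label{sec:hyperplane}

Now let $n\geq 4$, and fix a non-zero $h\in V$. Put $L=Kh$, $\bV=V/L$,
$\bS=S/(h)$ and $\PH=\Proj\bS$. Let $\bM_c$ be the kernel bundle of $\cO(c)$ on
the hyperplane $\PH$. The results of Section \ref{sec:lines} apply to $\PH$ and
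$\GL(\bV)$. Let $P\subset\GL(V)$ be the stabilizer of $L$, and write $L^e$ for
$L^{\otimes e}$. All modules in this section are finite dimensional and rational.

We call a $P$-module \emph{negligible} if every $P$-linear map from it to a
$\GL(V)$-module is zero.

\begin{lem}
\label{lem:negligible}
\begin{enumerate}
\item[(a)] Quotients and extensions of negligible modules are negligible. So is
the tensor product of a negligible module and a $\GL(V)$-module.
\item[(b)] If $\alpha_1>e$, then $L^e\otimes\Sch_\alpha\bV$ is negligible.
\end{enumerate}
\end{lem}

\begin{proof}
The first part of (a) is clear, and the second follows from the identity
$\Hom_P(A\otimes W,W')=\Hom_P(A,W^*\otimes W')$.

For (b), note that $P$ contains a Borel subgroup of $\GL(V)$. The module
$L^e\otimes\Sch_\alpha\bV$ is generated by an eigenvector of this subgroup of
weight $(e,\alpha_1,\alpha_2,\dots)$. This weight is not dominant, so the
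eigenvector maps to $0$ in every $\GL(V)$-module.
\end{proof}

The obstructions to our induction are the $P$-modules
$$
J^{r,j}(t)=H^1\bigl(\PH,\ \bw{r}M_{c-1}\otimes\bw{j}\bM_c(t)\bigr).
$$
They involve the restriction of $M_{c-1}$ to $\PH$, which fits into the
$P$-equivariant sequence
\begin{equation}
\label{eq:restrict}
0\to L\otimes S_{c-2}\otimes\cO_{\PH}\to M_{c-1}|_{\PH}\to\bM_{c-1}\to 0.
\end{equation}
The choice of a complement to $L$ in $V$ splits this sequence, though not
$P$-equivariantly.

\begin{lem}
\label{lem:obstruction}
Let $t\geq c\geq 4$ and $r+j\leq 2t+c-2$.
\begin{enumerate}
\item[(a)] If $j\geq t-c+3$, then $L^r\otimes J^{r,j}(t)$ is negligible.
\item[(b)] If $j\leq t-c+1$, then $L^{r-1}\otimes J^{r,j}(t+1)$ is negligible.
\end{enumerate}
\end{lem}

\begin{proof}
Because (\ref{eq:restrict}) splits, for every $u$ the $P$-module $J^{r,j}(u)$ has
a filtration with quotients
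$$
L^{r-a}\otimes\bw{r-a}S_{c-2}\otimes
H^1\bigl(\PH,\ \bw{a}\bM_{c-1}\otimes\bw{j}\bM_c(u)\bigr),\qquad 0\leq a\leq r.
$$
The middle factor is a $\GL(V)$-module, and $P$ acts on the last factor through
$\GL(\bV)$. Let $\Sch_\alpha\bV$ be a summand of the last factor. Since
$a+j\leq 3t-2$, Theorem \ref{thm:firstrow} applies to it for $u=t$ and for
$u=t+1$.

(a) Here $u=t$. By Lemma \ref{lem:negligible} it suffices to show that
$\alpha_1>e$, where $e=2r-a$. We have
$$
e=2(r+j)-j-(a+j)\leq 3t+3c-7-(a+j).
$$
In case (I) we have $a+j\geq t+2$. Then $e\leq 2t+3c-9$, and
$$
2(\alpha_1-e)\geq(t+1)(c+1)-2(2t+3c-9)=(t-5)(c-3)+4.
$$
In case (II) we have $a+j\geq 2t+2$. Then $e\leq t+3c-9$, and
$$
3(\alpha_1-e)\geq(t+3)c-3-3(t+3c-9)=(t-6)(c-3)+6.
$$
Both right-hand sides are positive for $t\geq 6$. They are also positive for the
remaining pairs $(t,c)=(4,4),(5,4),(5,5)$.

(b) Here $u=t+1$, and we must show that $\alpha_1>e$ for $e=2r-a-1$. Case (I)
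would give $t+3\leq(c-1)+j\leq t$, which is absurd. So we are in case (II), and
$2t+4\leq a+j\leq 2t+c-2$. In particular $c\geq 6$. Furthermore
$$
e\leq 2(r+j)-(a+j)-1\leq 2t+2c-9,
$$
and therefore
\begin{equation*}
3(\alpha_1-e)\geq(t+4)c-3-3(2t+2c-9)=(t-2)(c-6)+12>0.\qedhere
\end{equation*}
\end{proof}

\begin{thm}
\label{thm:vanishing}
Let $t\geq c\geq 3$. Then $H^1(\bigwedge^mM_c(t))=0$ for $m\leq 2t+c-2$.
\end{thm}

\begin{proof}
We use induction on $c$. The case $c=3$ is Corollary \ref{cor:lines}(a). Let
$c\geq 4$. The induction hypothesis says that
\begin{equation}
\label{eq:IH}
H^1(\bw{r}M_{c-1}(u))=0\qquad\text{for } u\geq c-1\text{ and } r\leq 2u+c-3.
\end{equation}

Let $M'$ be the kernel of $\bS_c\otimes\cO_\PP\to\cO_{\PH}(c)$. Locally on $\PP$
it is a submodule of the form $\cO^{b}\oplus h\cO\subset\cO^{b+1}$, so it is a
vector bundle. This local form also shows that there are $P$-equivariant exact
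sequences on $\PP$
\begin{gather}
\label{eq:sub}
0\to L\otimes\bw{j}\bS_c\otimes\cO(-1)\to\bw{j}M'\to\bw{j}\bM_c\to 0,\\
\label{eq:sup}
0\to\bw{j}M'\to\bw{j}\bS_c\otimes\cO\to\bw{j-1}\bM_c(c)\to 0,
\end{gather}
the second one for $j\geq 1$. The snake lemma gives the exact sequence
$$
0\to L\otimes M_{c-1}\to M_c\to M'\to 0.
$$
Hence $E=\bigwedge^mM_c(t)$ has a $P$-equivariant filtration
$0=E_{-1}\subset E_0\subset\dots\subset E_m=E$ with
$$
E_j/E_{j-1}=L^r\otimes\Gamma_j,\qquad
\Gamma_j=\bw{r}M_{c-1}\otimes\bw{j}M'(t).
$$
Here and below $r=m-j$. We establish four facts about this filtration.

\smallskip
\emph{Step 1: $H^2(E_j)=0$ for all $j$.} Corollary \ref{cor:lines}(b) gives
\begin{equation}
\label{eq:H2}
H^2(\bw{r}M_{c-1}(t-1))=0.
\end{equation}
Applied on $\PH$, together with the splitting of (\ref{eq:restrict}), it also
gives
$$
H^2\bigl(\PH,\ \bw{r}M_{c-1}\otimes\bw{j}\bM_c(t)\bigr)=0.
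$$
By (\ref{eq:sub}) we get $H^2(\Gamma_j)=0$ for every $j$, and the claim follows.

\smallskip
\emph{Step 2: the map $H^1(E_0)\to H^1(E)$ is zero.} Multiplication by $h$ on
$E_0$ and on $E$ yields a commutative diagram of connecting homomorphisms
$$
\begin{CD}
H^0(\PH,E_0(1)) @>>> H^1(E_0)\\
@VVV @VVV\\
H^0(\PH,E(1)) @>>> H^1(E).
\end{CD}
$$
The upper map is surjective, since $H^1(E_0(1))=0$ by (\ref{eq:IH}). View
$H^0(\PH,E(1))$ as a subspace of $\bigwedge^mS_c\otimes\bS_{t+1}$. The image of
the left map lies in $\bigwedge^m(hS_{c-1})\otimes\bS_{t+1}$. This space is
spanned by the elements $\omega\otimes fg$ with
$\omega\in\bigwedge^m(hS_{c-1})$, $f\in S_c$ and $g\in S_{t+1-c}$. The boundary
$\partial(f\wedge\omega\otimes g)$ is a section of $E(1)$ on $\PP$, and it is
congruent to $\omega\otimes fg$ modulo $h$. So the image of the left map consists
of sections that extend to $\PP$, and the lower map kills them.

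\smallskip
\emph{Step 3: $L^r\otimes H^1(\Gamma_j)$ is negligible for $1\leq j\leq t-c+2$.}
Set
$$
u=t-c+1,\qquad \cG=\bw{r}M_{c-1}(t),\qquad \cB=\bw{j-1}\bM_c(c),\qquad
W=\bw{r+1}S_{c-1}.
$$
By (\ref{eq:shift}) there is an exact sequence
\begin{equation}
\label{eq:W}
0\to\bw{r+1}M_{c-1}(u)\to W\otimes\cO(u)\to\cG\to 0.
\end{equation}
Together with (\ref{eq:sup}) it gives a commutative diagram of $P$-modules
$$
\begin{CD}
W\otimes\bw{j}\bS_c\otimes S_u @>>> W\otimes H^0(\cB(u))\\
@VVV @VV{\psi}V\\
\bw{j}\bS_c\otimes H^0(\cG) @>{\varphi}>> H^0(\cG\otimes\cB).
\end{CD}
$$
Since $r\leq 2t+c-3$, we have $H^1(\cG)=0$ by (\ref{eq:IH}). Thus $H^1(\Gamma_j)$
is the cokernel of $\varphi$.

Since $j\leq u+1$, Lemma \ref{lem:green}(b) gives
$H^1(\PH,\bigwedge^j\bM_c(u))=0$. So the upper map is surjective, and the image
of $\varphi$ contains the image of $\psi$. The same lemma gives $H^1(\cB(u))=0$.
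Tensoring (\ref{eq:W}) with $\cB$, we see that the cokernel of $\psi$ is
$J^{r+1,j-1}(t+1)$.

Hence $L^r\otimes H^1(\Gamma_j)$ is a quotient of $L^r\otimes J^{r+1,j-1}(t+1)$,
which is negligible by Lemma \ref{lem:obstruction}(b).

\smallskip
\emph{Step 4: $L^r\otimes H^1(\Gamma_j)$ is negligible for $j\geq t-c+3$.} Here
$j\geq 3$, so that
$$
r\leq 2t+c-5=2(t-1)+c-3.
$$
By (\ref{eq:IH}) we have $H^1(\bigwedge^rM_{c-1}(t-1))=0$. In view of
(\ref{eq:H2}), the sequence (\ref{eq:sub}) gives $H^1(\Gamma_j)\cong J^{r,j}(t)$.
Now apply Lemma \ref{lem:obstruction}(a).

\smallskip
Finally we show, by induction on $j$, that the $P$-linear map
$H^1(E_j)\to H^1(E)$ is zero. For $j=0$ this is Step 2. For $j\geq 1$, Step 1
gives an exact sequence
$$
H^1(E_{j-1})\to H^1(E_j)\to L^r\otimes H^1(\Gamma_j)\to 0.
$$
So, by induction, the map factors through $L^r\otimes H^1(\Gamma_j)$. This module
is negligible by Steps 3 and 4, and $H^1(E)$ is a $\GL(V)$-module. Thus the map
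is zero. For $j=m$ it is the identity of $H^1(E)$, and we conclude that
$H^1(E)=0$.
\end{proof}

\section{The Green-Lazarsfeld index of Veronese subrings}
\label{sec:index}

We return to an arbitrary number $n$ of variables and translate Theorem
\ref{thm:vanishing} into Koszul homology.

\begin{thm}
\label{thm:koszul}
Assume $\chara K=0$ and $c\geq 3$. Then
$$
H_i(\mm^c)_{ic+d}=0\qquad\text{for } d\geq 2c\text{ and } i\leq 2d-c-3.
$$
\end{thm}

\begin{proof}
The Koszul complex is $\Z^n$-graded. Its components of degrees
$(\gamma_1,\dots,\gamma_{n-1},0)$ form the Koszul complex in $n-1$ variables. So
we may add variables and assume $n\geq 4$. The assertion then follows from Lemma
\ref{lem:green}(a) and Theorem \ref{thm:vanishing}, with $m=i+1$ and $t=d-c$.
\end{proof}

\begin{thm}
\label{thm:index}
Assume $\chara K=0$ and $c\geq 3$. Then $S^{(c)}$ has property $N_{3c-3}$. If
$n\geq 3$, then
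$$
\ind(S^{(c)})=3c-3.
$$
\end{thm}

\begin{proof}
Let $i\leq 3c-3$ and $l\geq i+2$. Then $d=(l-i)c$ satisfies $d\geq 2c$ and
$i\leq 2d-c-3$. So $\beta^T_{i,l}(S^{(c)})=0$ by (\ref{eq:betti}) and Theorem
\ref{thm:koszul}. For $n\geq 3$ the property $N_{3c-2}$ fails by \cite{OP}; see
also \cite[Theorem 4.7]{BCR}.
\end{proof}

For a standard graded algebra $R=S/I$, let $\slope_S(R)$ be the supremum of the
ratios $l/i$ with $i\geq 1$ and $\beta^S_{i,l}(R)\neq 0$. Bruns, Conca and
R\"omer \cite[Theorem 5.2]{BCR} showed that $\ind(R^{(c)})\geq\ind(S^{(c)})$
whenever $c\geq\slope_S(R)$. Avramov, Conca and Iyengar \cite{ACI} showed that
$\slope_S(R)\leq 2$ if $R$ is Koszul. Combining these results with Theorem
\ref{thm:index} we obtain:

\begin{cor}
\label{cor:standard}
Assume $\chara K=0$, and let $R=S/I$ be standard graded. If
$c\geq\max\{3,\slope_S(R)\}$, then $\ind(R^{(c)})\geq 3c-3$. For a Koszul algebra
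$R$ this holds for every $c\geq 3$.
\end{cor}

\begin{rem}
For fixed $c\geq 3$, Theorem \ref{thm:index} and Corollary \ref{cor:standard}
remain true in all but finitely many characteristics, and the exceptional set
does not depend on $n$. Indeed, Green's theorem and the cited results
\cite[Theorems 4.7 and 5.2]{BCR} and \cite{ACI} hold over every field. So it is
enough to control the groups $H_i(\mm^c)_{ic+d}$ with $i\leq 3c-3$ and
$2c\leq d<i+c$. Their total degrees are bounded in terms of $c$. Up to renaming
the variables, their multigraded components are therefore computed by finitely
many complexes of finitely generated free abelian groups. Only finitely many
primes divide the torsion in the homology of these complexes.

We have not determined the exceptional primes. For $c=2$ the index does depend on
the characteristic, by a result of Andersen; see \cite[Remark 4.3]{BCR}.
\end{rem}

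\begin{rem}
Theorem \ref{thm:koszul} is sharp for $d=2c$ and $n\geq 3$. For $d>2c$, Ein and
Lazarsfeld \cite{EL} predict a range of vanishing that is in general longer than
ours. We do not settle that part of their conjecture.
\end{rem}

\end{document}
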